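\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}

\title{An optimal inverse theorem for small subsets in compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact connected semi-simple Lie group. We prove that every compact $K$-approximate subgroup of Haar measure less than $\delta^{C\log K}$ is covered by $K^C$ translates of the $\delta$-neighbourhood of a proper closed connected subgroup, where $C$ depends only on $G$. The threshold obtained by Machado in his proof of the Breuillard--Green conjecture was the reciprocal of a tower of exponentials. The exponent $\log K$ is optimal, already in $\SO_3(\R)$.

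This is one case of a product theorem with optimal bounds, valid for all $K$ and at all scales. For compact groups it also contains the product theorems for finite sets and for discretised sets. The proof uses no sum-product theorem. We reduce to the real line by means of central polynomials, and there we follow Fisher information through the scales.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a compact connected semi-simple Lie group of dimension $d>0$, with Haar probability measure $\mu_G$ and a fixed bi-invariant Riemannian metric. A symmetric subset $\Lambda$ containing $e$ is a \emph{$K$-approximate subgroup} if $\Lambda^2$ lies in a union of $K$ left translates of $\Lambda$. Tao's product-set estimates \cite{Tao} reduce the study of sets of doubling $K$ to that of approximate subgroups, at a cost polynomial in $K$.

The obvious approximate subgroups of small measure are the $\delta$-neighbourhoods $H_\delta$ of proper closed subgroups $H$. The main step in Machado's proof of the Breuillard--Green conjecture is a converse \cite[Thm.~1.4]{Machado}: if $\mu_G(\Lambda)$ is below a threshold depending on $K$ and $\delta$, then boundedly many translates of some $H_\delta$ cover $\Lambda$. For a group with $n$ simple factors, his threshold is the reciprocal of a tower of $n+1$ exponentials in a power of $1/\delta$. The question of improving it is raised at the end of that paper. We determine its true size.

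\begin{theorem}[Optimal inverse theorem]\label{Theorem: Inverse}
There is $C=C(G)$ with the following property. Let $K\geq2$ and $0<\delta\leq1/2$. If $\Lambda\subset G$ is a compact $K$-approximate subgroup with
\[\mu_G(\Lambda)<\delta^{C\log K},\]
then $\Lambda$ is covered by $K^C$ translates of $H_\delta$, for some proper closed connected subgroup $H$.
\end{theorem}

The theorem comes from a more precise statement, which remains useful when $K$ is as large as a power of $1/\delta$. For $K,M\geq2$ and $0<\delta\leq 1/2$, put
\[\theta=\theta(K,M,\delta):=\min\left(\log K,\ \frac{\log(1/\delta)}{\log M}\right).\]

\begin{theorem}[A product theorem at all scales]\label{Theorem: Trichotomy}
There are a constant $C$ and a finite list of proper closed subgroups, both depending only on $G$, with the following property. Let $K\geq2$, $M\geq K^C$ and $0<\delta\leq1/2$. Every compact $K$-approximate subgroup $\Lambda\subset G$ satisfies one of the following.
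\begin{enumerate}
\item[(i)] $\Lambda\subset H_\delta$, where $H$ is conjugate to a subgroup in the list.
\item[(ii)] The image of $\Lambda$ in some simple factor of the adjoint group is covered by $M$ balls of radius $\delta$.
\item[(iii)] $\mu_G(\Lambda)\geq\delta^{C\theta}$.
\end{enumerate}
\end{theorem}

Alternatives (i) and (ii) involve the scale $\delta$ alone. Excluding them therefore controls $\Lambda$ at every finer scale, without any assumption there. The exponent $\theta$ cannot be improved.

\begin{theorem}[Sharpness]\label{Theorem: Sharpness}
Let $G$ be almost simple. There are $C,c>0$ such that, whenever $2\leq K\leq M$ and $\theta\geq C$, some compact $K$-approximate subgroup $\Lambda$ with $0<\mu_G(\Lambda)\leq\delta^{c\theta}$ is not covered by $M$ translates of $H_\delta$ for any proper closed connected subgroup $H$.
\end{theorem}

Fix $K$ and $M$ and let $\delta\to0$. Then $\theta=\log K$. Hence the threshold in Theorem~\ref{Theorem: Inverse} cannot be replaced by $\delta^{o(\log K)}$, even if the number of translates is allowed to be an arbitrary function of $K$.

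\subsection{Historical background}
Approximate subgroups of compact Lie groups have been studied in three regimes, by three different methods.

For finite sets, Breuillard and Green \cite{BG} obtained polynomial bounds by adapting the proof of Jordan's theorem. Polynomial bounds for linear groups in general are due to Breuillard, Green and Tao \cite{BGTlinear} and to Pyber and Szab\'o \cite{PS}, following Helfgott \cite{Helfgott}.

For sets discretised at a scale $r$, with $K$ a small power of $1/r$, the product theorem is due to Bourgain and Gamburd \cite{BourgainGamburd}, de Saxc\'e \cite{Saxce}, and He and de Saxc\'e \cite{HS}. It rests on Bourgain's discretised sum-product theorem \cite{Bourgain} and is the main input in the known spectral gap results. It assumes non-concentration at a range of scales and concerns the limit $r\to0$ with fixed exponents, so it does not give Theorem~\ref{Theorem: Inverse} for bounded $K$. For single-scale hypotheses in the sum-product problem, see \cite{SW}.

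For bounded $K$ and small Haar measure, there are Carolino's qualitative structure theorem \cite{Carolino} and Machado's inverse theorem. Sets of nearly minimal doubling are described in \cite{JTZ,Machado2}. Jing and Tran \cite{JT} have recently announced a structure theorem for general approximate groups with quasi-polynomial bounds. In that generality polynomial bounds are impossible \cite{Eberhard}.

Theorem~\ref{Theorem: Trichotomy} covers the three regimes and the range between them. We recover the finite and the discretised product theorems in \S\ref{Subsection: Consequences}.

\subsection{A look at the methods}
Suppose that $G$ is almost simple and that (i) and (ii) fail. Then $\Ad(\Lambda)$ generates the matrix algebra $\End(\g)$ in a quantitative way. Evaluating a central polynomial on it produces a large set $R$ of \emph{scalars}, each a short integer combination of elements of $\Ad(\Lambda^C)$. Near the identity, the trace of $\Lambda$ on a one-parameter subgroup is therefore a set $V\subset\R$ that is approximately closed under addition and under multiplication by $R$.

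On the line, we record the normalised Fisher information $J(s)\in[0,1]$ of the uniform measure on $V$ smoothed at scale $2^{-s}$. It is near $0$ where $V$ looks like an interval and near $1$ where $V$ looks like a point. Adding an independent variable lowers $J$ at each scale, and the \emph{total} decrease over all scales is $O(\log K)$. There is no error term per scale, which is what allows $K$ to be bounded. A long range of scales on which $V$ is not full forces a definite decrease, so there are only $O(\log K)$ such ranges. This gives the first term in $\theta$. For the second, multiplication by $R$ translates the set of full scales, and Kemperman's inequality on a circle makes that set grow until it contains almost everything.

Multi-scale entropy arguments for convolutions go back to Hochman \cite{Hochman}. Error-free monotonicity between scales is used by Varj\'u \cite{Varju}, and Gaussian smoothing with Fisher information by Kittle \cite{Kittle}. The use of \L ojasiewicz's inequality to escape from subgroups is taken from \cite{Saxce,HS}. Generating balls from the conjugates of one element is the mechanism of \cite{Machado}. The growth of the set of full scales is modelled on the proof of Castelnuovo's genus bound.

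\subsection{Outline of the paper}
The statement on the line is proved in \S\ref{Section: Line}. We deduce Theorems~\ref{Theorem: Inverse} and~\ref{Theorem: Trichotomy} in \S\ref{Section: Group}, first for almost simple groups and then in general. The examples for Theorem~\ref{Theorem: Sharpness} are built in \S\ref{Section: Examples}. Some questions are collected in \S\ref{Section: Closing}.

\subsection{Notation}
Logarithms and entropies are in base $2$, and $\lambda$ denotes Lebesgue measure. We write $|g|=\dist(e,g)$, $B_r=\{g:|g|\leq r\}$ and $H_\delta=HB_\delta$. Quotient groups carry the quotient metric. Norms of endomorphisms of $\g$ are operator norms. A set is \emph{$r$-separated} if distinct points are at distance at least $r$.

The letters $C,c$ denote positive constants depending only on $G$ and its metric, and may change from line to line. Since $K\geq2$ and $\delta\leq1/2$, constant factors are absorbed into powers of $K$ or $\delta$. If $\Lambda$ is a $K$-approximate subgroup, then $\Lambda^m$ is covered by $K^{m-1}$ left translates of $\Lambda$. Balls about $e$ are invariant under conjugation, so $\Lambda B_r$ is a $CK$-approximate subgroup for every $r$.

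\section{Sums and dilates on the line via Fisher information}\label{Section: Line}

This section is devoted to the following result. Its constants depend only on $\epsilon$.

\begin{theorem}\label{Theorem: Line}
For every $0<\epsilon<1$ there is $C_\epsilon$ with the following property. Let $V\subset[-2,2]$ be a compact set of positive measure containing $0$ and $1$. Let $Q\geq2$, and let $R\subset[0,1]$ be a finite set with $|R|\geq Q^{C_\epsilon}$. Let $T\geq1$ be the integer such that the least gap of $R$ lies in $(2^{-T},2^{1-T}]$. Suppose that
\[Z:=V+V+V+RV-RV\]
is a union of at most $Q$ sets $P$ satisfying $P-P\subset V$. Then, for every integer
\[N\geq C_\epsilon\,T\min\left(\log Q,\ \frac{T}{\log|R|}\right),\]
the set $V$ has a $2^{-N}$-separated subset with at least $2^{(1-\epsilon)N}$ elements.
\end{theorem}

\subsection{Preliminaries to the proof}
\subsubsection{Binary trees}
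A \emph{tree of depth $0$} is a single real number. A \emph{tree of depth $j+1$} is a union $S=S_0\cup S_1$ of two trees of depth $j$ with $\min S_1-\max S_0\geq\frac14\diam S$. We call $S_0,S_1$ the children of $S$, and call the trees of positive depth occurring in this recursive description its \emph{nodes}. A child has at most $3/4$ of the diameter of its parent. The next lemma is a variant of the Sauer--Shelah lemma.

\begin{lemma}\label{Lemma: Tree}
Let $0<x\leq1$ and let $n,j\geq0$ be integers. A $1$-separated subset of a half-open interval of length $2^n$ with more than $x^{-j}(1+2x)^n$ elements contains a tree of depth $j$.
\end{lemma}

\begin{proof}
Let $f(n,j)$ be the largest size of such a subset containing no tree of depth $j$. Then $f(n,0)=0$ and $f(0,j)\leq1$. For $n,j\geq1$, cut the interval into quarters. Two non-adjacent quarters cannot both contain a tree of depth $j-1$. So the quarters containing one lie in an interval of length $2^{n-1}$ made of two quarters, and
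\[f(n,j)\leq f(n-1,j)+2f(n-1,j-1).\]
The bound follows by induction on $n$.
\end{proof}

\subsubsection{Translates in a circle}
Kemperman's inequality \cite{Kemperman} states that non-empty compact subsets of $\R/T\mathbb Z$ satisfy $\lambda(S+S')\geq\min(\lambda(S)+\lambda(S'),T)$. We need an averaged consequence.

\begin{lemma}\label{Lemma: Circle}
Let $E,U\subset\R/T\mathbb Z$ be measurable, with $\lambda(U)>0$. Then
\[\frac1{\lambda(U)}\int_U\lambda\bigl((E+u)\setminus E\bigr)\,du\geq\frac1{50}\min\bigl(\lambda(E),\,T-\lambda(E),\,\lambda(U)\bigr).\]
\end{lemma}

\begin{proof}
The integrand $\varphi(u)$ is continuous and subadditive, and is unchanged if $E$ is replaced by its complement. So assume $0<m:=\lambda(E)\leq T/2$. Since $\varphi\leq m$ and $\int(m-\varphi)=m^2$, the set $\{\varphi\leq m/4\}$ has measure at most $4m/3<T$.

Let $\tau$ exceed twice the average of $\varphi$ on $U$, and suppose $\tau\leq m/4$. The set $S=\{\varphi\leq\tau\}$ has measure at least $\lambda(U)/2$. For $j=\lfloor m/(4\tau)\rfloor\geq m/(8\tau)$, its $j$-fold sum lies in $\{\varphi\leq m/4\}$. Kemperman's inequality gives $j\lambda(U)/2\leq4m/3$, whence $\tau\geq3\lambda(U)/64$. Thus the average is at least $\min(m/8,3\lambda(U)/128)$.
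\end{proof}

\subsubsection{Fisher information}
Write $h$ for differential entropy and $I(f)=\int f'^2/f$ for the Fisher information of a density $f$. Let $\gamma$ be a standard Gaussian variable, independent of all other variables. For a bounded real random variable $X$ and $s\in\R$, set
\[J_X(s):=4^{-s}I(X+2^{-s}\gamma).\]
The functional $I$ is convex and translation invariant, so it decreases under convolution. Together with scaling, this gives, for independent $X,Y$ and $t>0$,
\[0\leq J_X\leq1,\qquad J_{X+Y}\leq\min(J_X,J_Y),\qquad J_{tX}(s)=J_X(s+\log t).\]
It also shows that $4^sJ_X(s)$ is non-decreasing. De Bruijn's identity \cite{DCT} reads
\begin{equation}\label{Eq: de Bruijn}
\frac{d}{ds}h(X+2^{-s}\gamma)=-J_X(s).
\end{equation}

\begin{lemma}\label{Lemma: Two points}
For $0<\eta<1$ there are $0<a<1/8$ and $c_\eta>0$ with the following property. If $(Y,Y')$ is an exchangeable pair of bounded variables independent of $X$, and $J_X(s)\geq\eta/4$, then
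\[J_X(s)-J_{X+Y}(s)\geq c_\eta\,\mathbb P\bigl(a\leq2^s|Y-Y'|\leq8a\bigr).\]
\end{lemma}

\begin{proof}
Take $a=\eta^{3/2}/200$ and rescale so that $s=0$. Let $f$ be the density of $X+\gamma$. Given the unordered pair $\{Y,Y'\}$, the variable $X+Y+\gamma$ has, up to translation, the density $m=(f_++f_-)/2$, where $f_\pm=f(\cdot\pm\sigma)$ and $\sigma=|Y-Y'|/2$. By convexity of $I$, it suffices to prove $I(f)-I(m)\geq c_\eta$ when $a/2\leq\sigma\leq4a$.

Write $f_\pm=m(1\pm w)$. Expanding $I(f)=\frac12(I(f_+)+I(f_-))$ gives
\[I(f)-I(m)=\int\frac{m\,w'^2}{1-w^2}\geq\int m\,w'^2.\]
Let $\Phi(x)=\int_{-\sigma}^\sigma f(x+y)\,dy$, so that $\Phi'=2mw$. As $f$ is a mixture of standard Gaussians, $y\mapsto\ln f(x+y)+y^2/2$ is convex. Hence $\Phi\leq2\sigma e^{\sigma^2/2}\max(f_+,f_-)\leq8\sigma m$. Integration by parts and the Cauchy--Schwarz inequality now give
\[\frac12\|f_+-f_-\|_1^2\leq2\int mw^2=-\int\Phi w'\leq8\sigma\left(\int m\,w'^2\right)^{1/2}.\]

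It remains to bound the left-hand side from below. The score $\psi=(f'/f)(X+\gamma)$ equals $-\mathbb E(\gamma\mid X+\gamma)$, so $\mathbb E\psi^4\leq3$. Since $\mathbb E\psi^2\geq\eta/4$, H\"older's inequality yields $\|f'\|_1=\mathbb E|\psi|\geq\eta^{3/2}/14$. Also $\|f''\|_1\leq\mathbb E|\gamma^2-1|\leq2$. By Taylor's formula,
\[\|f_+-f_-\|_1\geq2\sigma\|f'\|_1-2\sigma^2\geq\sigma\eta^{3/2}/10.\qedhere\]
\end{proof}

\subsection{Proof of the theorem on the line}
Put $L=\log Q$, $\ell=\log|R|$, $T'=2T+2$ and $\eta=\epsilon/10$, and let $a$ be given by Lemma~\ref{Lemma: Two points}. By hypothesis, $\ell/L$ is as large as we wish in terms of $\eta$. Each set $P$ lies in a translate of $V$, so $\lambda(Z)\leq Q\lambda(V)$.

We first show that $V$ branches in every range of $T'$ consecutive scales. Let $n_k$ be the number of dyadic intervals of length $2^{-k}$ meeting $V$, and let
\[b_k:=\sup_x\lambda\bigl(V\cap[x-2^{-k},x+2^{-k}]\bigr).\]

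\begin{lemma}\label{Lemma: Branching}
For every integer $k\geq0$ we have $n_kb_{k+T'}\leq2^{-\ell/2}\lambda(V)$. In particular, $n_{k+T'}\geq2^{\ell/2}n_k$.
\end{lemma}

\begin{proof}
Let $0\neq v\in V$. The set $Rv\subset Z$ has more than $2Q$ points and lies in an interval of length $|v|$. Two of them lie in the same half of this interval and in the same set $P$. Their difference $v'\in V$ satisfies $2^{-T}|v|\leq|v'|\leq|v|/2$. Starting from $1$ and iterating, we find $v\in V$ with $2^{-k-T}\leq|v|\leq2^{-k}$.

Let $B$ be the intersection of $V$ with an interval of length $2^{1-k-T'}$. Choose a point $x\in V$ in every third dyadic interval of length $2^{-k}$ that meets $V$. The sets $x+rv+B$, for these $x$ and for $r\in R$, are pairwise disjoint subsets of $Z$. Hence $n_k|R|\lambda(B)\leq3Q\lambda(V)$, which is the first claim. The second follows from $\lambda(V)\leq n_{k+T'}b_{k+T'}$.
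\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem: Line}]
Let $X,X'$ be independent and uniform on $V$, and write $J=J_X$. Suppose $Y$ is independent of $X$ and $X+Y$ takes values in $Z$. The difference
\[h(X+Y+2^{-s}\gamma)-h(X+2^{-s}\gamma)\]
is the mutual information of $Y$ and $X+Y+2^{-s}\gamma$. By the data processing inequality it lies between $0$ and $h(X+Y)-h(X)\leq L$. Therefore \eqref{Eq: de Bruijn} gives
\begin{equation}\label{Eq: Budget}
\int_\R(J-J_{X+Y})\,ds\leq L,
\end{equation}
and the integrand is non-negative.

Put $F(s)=\int_{s-1}^sJ$. Then $0\leq F\leq1$ and $F\leq4J$, so Lemma~\ref{Lemma: Two points} applies wherever $F\geq\eta$. Taking $Y=2X'$ in \eqref{Eq: Budget} shows that the negative part of $F'(s)=J(s)-J(s-1)$ has integral at most $L$. Hence the total variation of $F$ is at most $2L+1\leq3L$.

We bound the set where $F>2\eta$ in two ways.

\smallbreak
\emph{First bound.} For $k\geq0$, let $X_k'$ be uniform on the intersection of $V$ with the dyadic interval of length $2^{-kT'}$ containing $X'$. The pair $(X',X_k')$ is exchangeable. By Lemma~\ref{Lemma: Branching},
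\[\mathbb P\bigl(|X'-X_k'|\leq2^{-(k+1)T'}\bigr)\leq\frac{n_{kT'}b_{(k+1)T'}}{\lambda(V)}\leq\frac12.\]
So, with $I_k=[kT'+\log a,\,(k+1)T'+\log(8a)]$, we have
\[\int_{I_k}\mathbb P\bigl(a\leq2^s|X'-X'_k|\leq8a\bigr)\,ds\geq\frac32.\]
The intervals $I_k$ cover $[0,\infty)$ and overlap at most twice. By Lemma~\ref{Lemma: Two points} and \eqref{Eq: Budget} with $Y=X'$, there are at most $C_\eta L$ of them on which $F\geq\eta$ throughout. By the bound on the variation, there are at most $C_\eta L$ on which $F$ takes both a value below $\eta$ and a value above $2\eta$. Thus
\begin{equation}\label{Eq: First bound}
\lambda\{s\geq0:F(s)>2\eta\}\leq C_\eta TL.
\end{equation}

\smallbreak
\emph{Second bound.} Let $U\subset[0,T)$ be the union of the intervals $[j-1,j)$, $j\in\mathbb N$, for which $R-R$ meets $(2^{-j},2^{1-j}]$. If there are $q$ of them then $|R|\leq2^q$. Indeed, cutting a subset of $R$ at the midpoint of its convex hull moves the diameter of each part to a lower dyadic range. Hence $\ell\leq\lambda(U)\leq T$.

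Let $t=2^{-u}\in R-R$. Taking $Y=tX'$ in \eqref{Eq: Budget} gives $\int(J(s+u)-J(s))_+\,ds\leq L$, and the same holds for $F$ by averaging. Every point of $U\cup\{T\}$ is within distance $1$ of such a number $u$. By the bound on the variation,
\[\int_\R\bigl(F(s+u)-F(s)\bigr)_+\,ds\leq4L\qquad(u\in U\cup\{T\}).\]
By the layer-cake formula, there is $\tau\in[\eta,2\eta]$ such that $\Sigma:=\{F<\tau\}$ satisfies
\begin{equation}\label{Eq: Shifts}
\lambda\bigl((\Sigma+T)\setminus\Sigma\bigr)+\frac1{\lambda(U)}\int_U\lambda\bigl((\Sigma+u)\setminus\Sigma\bigr)\,du\leq\frac{8L}\eta.
\end{equation}

Let $E_k$ be the image of $\Sigma\cap[kT,(k+1)T)$ in $\R/T\mathbb Z$, and let $m_k=\lambda(E_k)$. Write $e_k(u)$ for the measure of $(\Sigma+u)\setminus\Sigma$ in $[kT,(k+2)T)$. Then $\lambda(E_k\setminus E_{k+1})\leq e_k(T)$. For $u\in U$ we also have $\lambda((E_k+u)\setminus E_{k+1})\leq e_k(u)+e_k(T)$: first add $u$, and then add $T$ if the result is still below $(k+1)T$. Averaging over $u$ and applying Lemma~\ref{Lemma: Circle} and \eqref{Eq: Shifts}, we obtain numbers $e_k\geq0$ with
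\begin{equation}\label{Eq: Recursion}
m_{k+1}\geq m_k+\frac1{50}\min(m_k,T-m_k,\ell)-e_k,\qquad\sum_{k\geq0}e_k\leq\frac{32L}\eta\leq10^{-5}\ell.
\end{equation}

To start this recursion, put $b=\lceil T/\ell\rceil$. We claim that
\begin{equation}\label{Eq: Seed}
\sum_{k<4b}m_k\geq\ell/200.
\end{equation}
By Lemma~\ref{Lemma: Branching}, $V$ has a $2^{-bT'}$-separated subset with more than $2^{b\ell/4}$ elements. After rescaling, apply Lemma~\ref{Lemma: Tree} with
\[n=bT'+3\leq7bT,\qquad x=\frac{\ell}{200T},\qquad j=\lfloor\ell/64\rfloor.\]
This is allowed, since $n\log(1+2x)\leq3xn\leq b\ell/8$ and $j\log(1/x)\leq8bj\leq b\ell/8$. So $V$ contains a tree of depth $j$ whose nodes have diameters in $[2^{-bT'},4]$. Let $Y$ be uniform on this tree.

For a given $s$, the nodes $S$ with $6a<2^s\diam S\leq8a$ are pairwise disjoint. Let $p(s)$ be the probability that $Y$ lies in one of them. In each of these nodes, match the two children by a bijection. Let $Y'$ be the partner of $Y$, with $Y'=Y$ outside these nodes. Lemma~\ref{Lemma: Two points} gives $J(s)-J_{X+Y}(s)\geq c_\eta p(s)$ for $s\notin\Sigma$. Each point of the tree belongs to $j$ nodes, so $\int p=j\log(4/3)$. Moreover $p\leq1$, and $p$ vanishes outside $[\log a,4bT]$. By \eqref{Eq: Budget},
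\[\lambda(\Sigma\cap[0,4bT])\geq j\log(4/3)-\log(1/a)-C_\eta L\geq\ell/200,\]
which proves \eqref{Eq: Seed}.

It follows that $m_k\geq\ell/20000$ for all $k\geq4b$. If $m_k\geq\ell/2$ for some $k<4b$, this is immediate from \eqref{Eq: Recursion}. Otherwise the minimum in \eqref{Eq: Recursion} equals $m_k$ for all $k<4b$, and we sum the recursion using \eqref{Eq: Seed}.

On the other hand, $m_k\leq T$ for all $k$, so \eqref{Eq: Recursion} gives $\sum_k\min(m_k,T-m_k,\ell)\leq100T$. Each $k\geq4b$ with $m_k<(1-\eta)T$ contributes at least $\min(\eta,1/20000)\ell$ to this sum. Hence $m_k\geq(1-\eta)T$ for all but $C_\eta T/\ell$ values of $k\geq0$, and
\begin{equation}\label{Eq: Second bound}
\lambda\{s\in[0,N]:F(s)>2\eta\}\leq\eta N+C_\eta T^2/\ell.
\end{equation}

\smallbreak
\emph{Conclusion.} By \eqref{Eq: First bound} and \eqref{Eq: Second bound},
\[\int_0^NJ\leq1+\int_0^NF\leq3\eta N+C_\eta T\min(L,T/\ell).\]
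Conditioning on the dyadic interval containing $X$, and using that Gaussians maximise entropy for a given variance, we get $h(X+2^{-N}\gamma)\leq\log n_N-N+3$. As $h(X+\gamma)>0$, identity \eqref{Eq: de Bruijn} yields $\log n_N\geq N-\int_0^NJ-3$. For $N$ as in the statement this is at least $(1-\epsilon)N+1$. Choose a point of $V$ in every second interval counted by $n_N$.
\end{proof}

\section{Approximate subgroups far from subgroups}\label{Section: Group}

Passing to the adjoint group increases the measure of $\Lambda$ by at most a constant factor, and alternatives (i) and (ii) lift to $G$. So, until \S\ref{Subsection: Consequences}, we assume that $G=G_1\times\cdots\times G_n$ with each $G_i$ simple and centreless. We write $\g=\bigoplus\g_i$. The $\g_i$ are absolutely irreducible and pairwise inequivalent representations of $G$, so $\Ad(G)$ spans the algebra $\mathcal M:=\bigoplus\End(\g_i)$.

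\subsection{Preliminaries}
The first lemma is Bogolyubov's argument combined with quasirandomness, as in \cite{Gowers}.

\begin{lemma}\label{Lemma: Bogolyubov}
If $S\subset G$ is compact and symmetric and $\mu_G(S)=\alpha>0$, then $B_{c\alpha^2}\subset S^4$.
\end{lemma}

\begin{proof}
Let $f=1_S$ and $\psi=f*f*f*f$. Then $\psi(g)=\sum_\pi d_\pi\tr(\hat f(\pi)^4\pi(g))$, where $\pi$ runs over the irreducible representations and $\hat f(\pi)$ is self-adjoint. The trivial representation gives $\psi(e)\geq\alpha^4$. By Plancherel's identity, $\|\hat f(\pi)\|^2\leq\alpha/d_\pi$, and the terms with $d_\pi>8/\alpha^2$ contribute at most $\alpha^4/8$ to $\psi(e)$.

A weight of $\pi$ takes a value of modulus less than $d_\pi$ on every coroot. Since $G$ is semi-simple, it follows that $\|\pi(g)-\Id\|\leq Cd_\pi|g|$. Therefore $\psi(g)\geq\psi(e)(3/4-C|g|/\alpha^2)$, which is positive on $B_{c\alpha^2}$.
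\end{proof}

\begin{lemma}\label{Lemma: Spanning}
There is a finite list of proper closed subgroups with the following property. Let $0<\delta\leq1/2$, and let $\Lambda$ be a compact symmetric set containing $e$. Either $\Lambda\subset H_\delta$ for a conjugate $H$ of a subgroup in the list, or
\begin{enumerate}
\item[(A)] there are $x_1,\ldots,x_D\in\Lambda^C$, with $D\leq C$, such that every $y\in\mathcal M$ can be written $y=\sum c_j\Ad(x_j)$ with $|c_j|\leq\delta^{-C}\|y\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\dim\mathcal M$. Maximising a volume in the span of $\Ad(\Lambda)$, choose $s=(s_1,\ldots,s_D)\in\Lambda^{\times D}$ such that every element of $\Ad(\Lambda)$ is a combination of the $\Ad(s_j)$ with coefficients in $[-1,1]$. For $z\in G^{\times D}$, let $\Phi(z)$ be the largest absolute value of a determinant in $\mathcal M$ formed from $D$ words of length at most $D$ in the $\Ad(z_j)^{\pm1}$. The spans of the words of bounded length increase strictly until they stabilise. So $\Phi(z)=0$ exactly when the group generated by the $\Ad(z_j)$ does not span $\mathcal M$.

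Let $C_1$ be a large constant. If $\Phi(s)\geq\delta^{C_1}$, then (A) follows from Cramer's rule. Suppose $\Phi(s)<\delta^{C_1}$. The function $\Phi$ is continuous and semi-algebraic on a compact set. By \L ojasiewicz's inequality \cite[Cor.~2.6.7]{BCR}, $s$ is within $C\Phi(s)^c$ of a zero $z$ of $\Phi$. The group generated by the $\Ad(z_j)$ spans a proper subalgebra $\mathcal A\subset\mathcal M$ closed under transposition, and all of $\Ad(\Lambda)$ is within $C\delta^{cC_1}$ of $\mathcal A$.

Put $H=\{g:\Ad(g)\in\mathcal A\}$. It is a proper closed subgroup, and $\Ad(H)$ spans $\mathcal A$. By the double commutant theorem, $H$ is the stabiliser of any tuple spanning the commutant of $\mathcal A$ in $\End(\g)$. A linear action of a compact Lie group has finitely many orbit types \cite[Ch.~IV]{Bredon}, so $H$ belongs to one of finitely many conjugacy classes. For each class, fix a representative and a basis $(y_l)$ of the commutant. The orbit map of this basis is a smooth embedding of $G/H$, so
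\[\dist(g,H)\leq C\max_l\|\Ad(g)y_l-y_l\Ad(g)\|\leq C\dist(\Ad(g),\mathcal A).\]
This inequality is preserved by conjugation. For $C_1$ large, it gives $\Lambda\subset H_\delta$.
\end{proof}

If (i) and (ii) fail, then $\Lambda$ satisfies (A) and
\begin{enumerate}
\item[(B)] the image of $\Lambda$ in each $G_i$ has a $\delta$-separated subset with at least $M$ elements.
\end{enumerate}
Theorem~\ref{Theorem: Trichotomy} is therefore a consequence of the following statement.

\begin{proposition}\label{Proposition: Main}
Let $\Lambda$ be a compact $K$-approximate subgroup satisfying \emph{(A)} and \emph{(B)}, with $M\geq K^{C_0}$ for a sufficiently large constant $C_0$. Then $\mu_G(\Lambda)\geq\delta^{C\theta}$.
\end{proposition}

Both hypotheses pass to larger sets and to products of some of the $G_i$. Replacing $\Lambda$ by $\Lambda B_t$ and letting $t\to0$, we may assume $\mu_G(\Lambda)>0$. By (B) we have $K\leq M\leq\delta^{-C}$, and hence $\theta\geq c$.

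We record two elementary facts. First, (A) implies:
\begin{enumerate}
\item[(A$'$)] if $0\neq v\in\g_i$, then some of the vectors $\Ad(x_j)v$ form a basis of $\g_i$ in which every $w\in\g_i$ has coordinates at most $\delta^{-C}|w|/|v|$.
\end{enumerate}
To see this, write $w=yv$ with $\|y\|=|w|/|v|$, expand $y$ by (A), and take a basis of maximal volume. Second, by counting boxes:
\begin{enumerate}
\item[(S)] if $M$ points of $\R^q$ are $r$-separated in the maximum norm, then the values of one coordinate include an $r$-separated set of size at least $M^{1/q}/2$.
\end{enumerate}

\subsection{Short elements and scalars}

\begin{lemma}\label{Lemma: Short elements}
For every $0<\rho\leq\delta$ there is $v\in\g$ with $\exp v\in\Lambda^2$ and $\delta^C\rho\leq|v|\leq\rho$.
\end{lemma}

\begin{proof}
Fix a small constant $\rho_0$ such that $\exp$ is bi-Lipschitz on the ball of radius $\rho_0$. By (B) and the pigeonhole principle, there is $v$ with $\exp v\in\Lambda^2$ and $\delta\leq|v|\leq\rho_0$. It therefore suffices to pass from any $v$ with $\exp v\in\Lambda^2$ and $0<|v|\leq\rho_0$ to another such vector $v'$ with $\delta^C|v|\leq|v'|\leq|v|/2$.

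Let $v_i\in\g_i$ be the largest component of $v$. By (A$'$),
\[\max_j|y\Ad(x_j)v_i|\geq\delta^C\|y\|\,|v|\qquad(y\in\End(\g_i)).\]
Apply this to the differences of elements of $\Ad(\Lambda)$, restricted to $\g_i$. By (B) and (S), for some $j$ the vectors $\Ad(gx_j)v$, $g\in\Lambda$, include a $\delta^C|v|$-separated set of size $M^c$. Their exponentials lie in $\Lambda^C\cap B_{|v|}$. This set is a union of $K^C<M^c$ pieces, each of diameter at most $|v|/2$ and contained in a left translate of $\Lambda$. Two of the exponentials, say $g'$ and $g''$, lie in the same piece, and we take $\exp v'=g'^{-1}g''$.
\end{proof}

Formanek \cite{Formanek} and Razmyslov \cite{Razmyslov} proved that matrix algebras have \emph{central polynomials}. In multilinear form, their theorem says that there is a multilinear polynomial $P$ in non-commuting variables, with integer coefficients, whose values on real $d\times d$ matrices are scalar matrices and are not all zero.

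\begin{lemma}\label{Lemma: Scalars}
Suppose $n=1$. There is a $\delta^C$-separated set $R\subset[0,1]$ with $|R|\geq M^c$ such that, for every $r\in R$, the matrix $r\Id$ is a sum of at most $C$ elements of $\pm\Ad(\Lambda^C)$.
\end{lemma}

\begin{proof}
Write $P=p\Id$ on $\mathcal M=\End(\g)$. For $y\in\mathcal M$, consider the multilinear form
\[(y_0,\ldots,y_q)\longmapsto p(y_0\,y\,y_1,y_2,\ldots,y_q).\]
It is non-zero when $y\neq0$, because the products $y_0yy_1$ then span $\mathcal M$. So its norm is at least $c\|y\|$. By (A), it has a value of modulus at least $\delta^C\|y\|$ at a tuple with all $y_l\in\{\Ad(x_1),\ldots,\Ad(x_D)\}$.

These tuples define boundedly many linear functionals of $y$. By (B) and (S), one of them takes $M^c$ values on $\Ad(\Lambda)$ that are $\delta^C$-separated. The values are bounded by $C$, and each, multiplied by $\Id$, is a sum of at most $C$ elements of $\pm\Ad(\Lambda^C)$. Keep those in a most popular interval of length $1$ and subtract the least of them.
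\end{proof}

\subsection{The almost simple case}

\begin{proof}[Proof of Proposition~\ref{Proposition: Main} for $n=1$]
Write $\phi(\rho)=\mu_G(\Lambda B_\rho)$. We claim that
\begin{equation}\label{Eq: Squaring}
\phi(\rho^2)\geq\rho^{1/16}\phi(\rho)\qquad\text{whenever }\rho\leq\delta^{C\theta}.
\end{equation}
Let $\Lambda_1=\Lambda B_{\rho^2}$, a $CK$-approximate subgroup. Take $v$ from Lemma~\ref{Lemma: Short elements} and $R$ from Lemma~\ref{Lemma: Scalars}, and put
\[V:=\{t\in[-2,2]:\exp(tv)\in\Lambda_1^2\}.\]
This set is compact and contains $1$ and a neighbourhood of $0$.

For boundedly many vectors $w_l$ of norm $O(\rho)$, the Baker--Campbell--Hausdorff formula gives $\exp(\sum w_l)\in\prod\exp(w_l)\,B_{C\rho^2}$. Also $B_{C\rho^2}\subset\Lambda_1^C$. By Lemma~\ref{Lemma: Scalars}, it follows that $\exp(rtv)\in\Lambda_1^C$ for $r\in R$ and $t\in V$. Hence $\exp(Zv)\subset\Lambda_1^C$, where $Z\subset[-10,10]$ is as in Theorem~\ref{Theorem: Line}. Split $Z$ according to the unit interval containing $t$ and to a left translate of $\Lambda_1$ containing $\exp(tv)$. This gives at most $Q=K^C$ pieces $P$, each with $P-P\subset V$.

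Apply Theorem~\ref{Theorem: Line} with $\epsilon=1/(32d)$ and $N=\lfloor\log(1/\rho)\rfloor$. Its hypotheses hold because $|R|\geq M^c\geq Q^{C_\epsilon}$, $T\leq C\log(1/\delta)$ and $N\geq C\theta\log(1/\delta)$. We obtain a $\rho$-separated set $V'\subset V$ of size at least $\rho^{-(1-\epsilon)}/2$.

Let $v_1,\ldots,v_d$ be the basis given by (A$'$). The points $\exp(\sum t_jv_j)$ with $t_j\in V'$ lie in $\Lambda_1^C\cap B_{C\rho}$ and are $\delta^C\rho^2$-separated. Surrounding them by disjoint balls, we find
\[\mu_G(\Lambda_1^C\cap B_{C\rho})\geq\delta^C\rho^{2d-(1-\epsilon)d}=\delta^C\rho^{d+1/32}.\]
By a packing argument, this set has at least $c\rho^{-d}\phi(\rho)$ pairwise disjoint left translates by elements of $\Lambda$. Their union lies in a bounded power of $\Lambda_1$, which has measure at most $K^C\phi(\rho^2)$. So $\phi(\rho^2)\geq\delta^C\rho^{1/32}\phi(\rho)$, and \eqref{Eq: Squaring} follows.

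Fix $j$ with $2^j\geq16d$. Starting from $\phi(\rho)\geq c\rho^d$ and applying \eqref{Eq: Squaring} $j$ times, we get $\phi(r)\geq cr^{1/8}$ for $r=\rho^{2^j}$. Thus $\phi(r)\geq r^{1/4}$ for all $r\leq\delta^{C\theta}$.

Finally, let $\alpha=\mu_G(\Lambda)$, and let $r=c\alpha^2$ be the radius in Lemma~\ref{Lemma: Bogolyubov}. If $r>\delta^{C\theta}$, we are done. Otherwise
\[(c\alpha^2)^{1/4}\leq\phi(r)\leq\mu_G(\Lambda^5)\leq K^4\alpha,\]
so $\alpha\geq cK^{-8}\geq\delta^{C}$. Since $\theta\geq c$, this concludes the proof.
\end{proof}

\subsection{From almost simple to semi-simple}
We argue by induction on $n$. The point is to find an element of a bounded power of $\Lambda$ that lies in a single factor and is not too close to $e$. Its conjugates then fill a ball in that factor.

\begin{proof}[Proof of Proposition~\ref{Proposition: Main} for $n\geq2$]
By induction, the images of $\Lambda$ in all the groups $G_i$ and $G/G_i$ have measure at least $\delta^{C\theta}$. Fix a constant $\rho_1$ with $10\rho_1$ below the injectivity radius. Boundedly many translates of $\Lambda^2\cap B_{\rho_1}$ cover $\Lambda$. By Lemma~\ref{Lemma: Bogolyubov}, there is $\beta=\delta^{C\theta}\leq\delta$ such that the image of
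\[S:=(\Lambda^2\cap B_{\rho_1})^4\subset\Lambda^8\cap B_{4\rho_1}\]
in each of these groups contains the ball of radius $\beta$. It suffices to prove $\mu_G(\Lambda)\geq\beta^C$.

\smallbreak
Put $q=C_1/\beta$, with $C_1$ a large constant. By (A), the projection onto any $\g_i$ has the form $\sum c_j\Ad(x_j)$, and the integers $p_j=\lfloor qc_j\rfloor$ satisfy $\sum|p_j|\leq q'$, where $q'=\beta^{-C}\geq q$ does not depend on $i$. By Lemma~\ref{Lemma: Short elements}, choose $w$ with $\exp w\in\Lambda^2$ and $\beta^C\leq|w|\leq\beta/(2q'^2)$. Let $i$ be the index of its largest component $w_i$, and use the integers $p_j$ for this $i$. The Baker--Campbell--Hausdorff formula gives
\[g:=\prod_j\bigl(x_j\exp(w)x_j^{-1}\bigr)^{p_j}=\exp\xi,\qquad\xi=qw_i+O(|w|),\]
with an implied constant independent of $C_1$. For $C_1$ large, $cq|w|\leq|\xi|\leq\rho_1$. Choose an integer $k\leq C/(q|w|)$ with $5\rho_1\leq k|\xi|\leq6\rho_1$.

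Write $g^k=u_1\cdots u_m$, where $m\leq kq'$ and each $u_l$ is one of the elements $x_j\exp(\pm w)x_j^{-1}\in\Lambda^C$. The image of any partial product in $G/G_i$ has distance from $e$ at most
\[Ck|w|+q'|w|\leq C/q+\beta/2\leq\beta.\]
So there are $s_l\in S$ with the same image as $u_1\cdots u_l$, where $s_0=e$. The elements $h_l=s_l^{-1}s_{l-1}u_l$ belong to $\Lambda^C\cap G_i$. By bi-invariance,
\[\sum_l|h_l|\geq\dist(g^k,s_m)\geq\rho_1.\]
Hence there is $h\in\Lambda^C\cap G_i$ with $|h|\geq\rho_1/m\geq\beta^C$.

\smallbreak
As $G_i$ is centreless, there is a unit vector $\zeta\in\g_i$ such that $u=\zeta-\Ad(h)\zeta$ has norm at least $\beta^C$. The curve $\Gamma(t)=\exp(t\zeta)h\exp(-t\zeta)h^{-1}$ has $\Gamma'(0)=u$. It lies in $\Lambda^C\cap G_i$ for $|t|\leq\beta$, because $\exp(t\zeta)$ is then the $i$-th coordinate of an element of $S$. Apply (A$'$) to $u$, and consider the map
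\[(t_j)\longmapsto\prod_jx_j\Gamma(t_j)x_j^{-1}\in G_i,\]
where $j$ runs over the indices of the resulting basis. Its second derivatives are bounded by $C$, and the inverse of its differential at $0$ has norm at most $\beta^{-C}$. By the inverse function theorem, $\Lambda^C\cap G_i$ contains a ball of $G_i$ of radius $\beta^C$.

The image of $\Lambda$ in $G/G_i$ has measure at least $\beta^C$. By Fubini's theorem, $\mu_G(\Lambda^{C})\geq\beta^C$. Since $K\leq\beta^{-C}$, we conclude that $\mu_G(\Lambda)\geq\beta^C$.
\end{proof}

\subsection{Consequences}\label{Subsection: Consequences}

\begin{proof}[Proof of Theorem~\ref{Theorem: Inverse}]
Apply Theorem~\ref{Theorem: Trichotomy} with $M=K^C$. As $\theta\leq\log K$, alternative (iii) is excluded. In case (i), take the identity component of $H$. In case (ii), take the identity component of the kernel of the projection to the simple factor. Both have bounded index in the subgroup concerned.
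\end{proof}

Suppose that $\mu_G(\Lambda)=0$, for instance that $\Lambda$ is finite. Then (i) or (ii) holds with $M=K^C$ for every $\delta$. Letting $\delta\to0$ and using compactness, we see that $\Lambda$ lies in a proper closed subgroup or has at most $K^C$ images in some simple factor. This is the product theorem for finite subsets of compact groups.

Next, let $A$ be a non-empty open set with $\mu_G(A^3)\leq K\mu_G(A)$. By \cite[\S3]{Tao}, it lies in an open $K^C$-approximate subgroup $\Lambda$ of measure at most $K^C\mu_G(A)$. The closure of $\Lambda$ is again $K^C$-approximate and lies in $\Lambda^2$. So Theorem~\ref{Theorem: Trichotomy} holds for $A$, with a larger constant.

In particular, let $0<\kappa<1$, and let $A$ be an open $r$-neighbourhood of some set, with $\mu_G(A)\leq r^\kappa$ and $r$ small. For $\delta=r^{c\kappa^2}$, $M=\delta^{-\kappa}$ and $K=M^c$, alternative (iii) is impossible. Unless $A$ satisfies (i) or (ii), we therefore have $\mu_G(A^3)\geq M^c\mu_G(A)$, a gain of a power of $1/r$. This is the discretised product theorem of \cite{Saxce,HS} for compact groups, with non-concentration assumed at the scale $\delta$ only.

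\section{Sharpness of the threshold}\label{Section: Examples}

The examples are boxes in a nilpotent congruence subgroup over a truncated polynomial ring, evaluated at a small real number. They are in the spirit of the nilprogressions of \cite{BGT}. Each power of the variable multiplies the approximation constant by a bounded factor and the measure by a power of $\delta$.

\begin{proof}[Proof of Theorem~\ref{Theorem: Sharpness}]
Choose a basis $e_1,\ldots,e_d$ of $\g$ with integer structure constants, which exists by Chevalley's theorem. Call an endomorphism of $\g$ \emph{integral} if its matrix in this basis is. Put $W=C_1M$ and $k=\lfloor c_1\theta\rfloor$, where $C_1$ is large and $c_1$ is then small. We assume $\theta\geq1/c_1$, so that $k\geq1$. Since $k\leq\log K\leq M$ and $k\leq c_1\log(1/\delta)/\log M$, we can arrange, for any prescribed constant $C$, that
\begin{equation}\label{Eq: Parameters}
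C^k\leq K,\qquad(CWk)^{Ck}\leq1/\delta.
\end{equation}
In particular $W^2\delta\leq1$.

For $y\in\End(\g)$, let $\|y\|_*$ be the infimum of $\sum_iW^{-i}\|a_i\|$ over the expansions
\[y=\sum_{i\geq1}a_i\delta^i\qquad\text{with $i!\,a_i$ integral for all }i<k.\]
Since $W\delta\leq1$, absorbing the terms with $i>k$ into $a_k$ does not increase the sum. So we may take $a_i=0$ for $i>k$, the infimum is attained, and the sublevel sets of $\|\cdot\|_*$ are compact. The function $\|\cdot\|_*$ is even and subadditive. It is also submultiplicative, because $i!\,j!$ divides $(i+j)!$. Define
\[\Lambda:=\{g\in G:\|\Ad(g)-\Id\|_*\leq1,\ \|\Ad(g^{-1})-\Id\|_*\leq1\}.\]
This is a compact symmetric neighbourhood of $e$.

\smallbreak
We check that $\Lambda$ is a $K$-approximate subgroup. Every $g\in\Lambda^2$ satisfies $\|\Ad(g^{\pm1})-\Id\|_*\leq3$. The corresponding tuples $(a_1,\ldots,a_k)$ lie in a ball of radius $3$ in a normed space of dimension $kd^2$. This ball is a union of $C^k$ sets of diameter at most $1/4$. If the tuples of $g,h\in\Lambda^2$ lie in the same set, then
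\[\|\Ad(h^{-1}g)-\Id\|_*=\|\Ad(h^{-1})(\Ad(g)-\Ad(h))\|_*\leq(1+3)/4=1,\]
and likewise with $g$ and $h$ exchanged. Thus $g\in h\Lambda$. By \eqref{Eq: Parameters}, $K$ translates of $\Lambda$ cover $\Lambda^2$.

For $g\in\Lambda$ and $i<k$, there are at most $(CW^ii!)^{d^2}$ possible values of $a_i$. So $\Ad(\Lambda)$ is covered by $(CWk)^{Ck^2}$ balls of radius $(W\delta)^k$. By \eqref{Eq: Parameters},
\[\mu_G(\Lambda)\leq(CWk)^{Ck^2}\delta^{dk}\leq\delta^k\leq\delta^{c\theta}.\]

\smallbreak
Let $\mathcal X\subset\g$ be the set of vectors with integer coordinates in $[0,cW]$, where $c$ is so small that $\|\ad X\|\leq W/2$ on $\mathcal X$. For $X\in\mathcal X$, the exponential series gives $\|\Ad(\exp(\pm\delta X))-\Id\|_*\leq e^{1/2}-1$. Hence $\exp(\delta\mathcal X)\subset\Lambda$.

Let $H$ be a proper closed connected subgroup. If it is trivial, enlarge it to a maximal torus. Let $\Pi$ be the orthogonal projection onto its Lie algebra. Suppose that $\exp(\delta X)$ and $\exp(\delta X')$ lie in one left translate of $H_\delta$, with $X,X'\in\mathcal X$. Then $g=\exp(-\delta X')\exp(\delta X)$ lies in $H_{2\delta}$, and $\Ad(g)=\Id+\delta\ad(X-X')+O(W^2\delta^2)$. Therefore
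\[\|(\Id-\Pi)\ad(X-X')\Pi\|\leq C.\]
Since $\g$ is simple and Grassmannians are compact, some $l$ satisfies $\|(\Id-\Pi)\ad(e_l)\Pi\|\geq c$, with $c$ independent of $H$. So one translate of $H_\delta$ accounts for at most $C$ points of $\mathcal X$ on each line parallel to $e_l$. At least $cW/C$ left translates are needed to cover $\Lambda$, and this exceeds $M$ for $C_1$ large. The same holds for right translates, by symmetry.
\end{proof}

\section{Closing remarks}\label{Section: Closing}

\subsection{Dependence on the group}
Our bounds are optimal in $K$, $M$ and $\delta$, but the constant $C$ depends on $G$, and we have not computed it. The dependence enters mainly through the degree of the central polynomial and the exponent in \L ojasiewicz's inequality. Theorem~\ref{Theorem: Line} involves neither. A thin neighbourhood of a subgroup of codimension $m$ has doubling about $2^m$ and measure about $\delta^m$, so the shape $\delta^{C\log K}$ is also the natural one in high rank.

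\begin{problem}
Does Theorem~\ref{Theorem: Inverse} hold with an absolute constant $C$, for the metric given by the operator norm in the adjoint representation?
\end{problem}

\subsection{Exact minimisers}
Our methods lose powers of $K$ and say nothing about the exact minimal doubling. In particular, we do not settle the conjecture of \cite{JTZ} that $\mu_G(A^2)\geq4\mu_G(A)(1-\mu_G(A))$ for all compact $A\subset\SO_3(\R)$ of measure at most $1/2$.

\end{document}
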